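\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\UH}{\mathbf{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Oint}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\ghn}{{\Gamma\backslash\mathbf{H}^n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\gs}{\mathsf{g}}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

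\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Gaussian Moments for Hilbert Modular Eisenstein Series]{Gaussian Moments and Quantum Unique Ergodicity at the Wavelength Scale for Eisenstein Series on the Hilbert Modular Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J. L. Truelsen proved quantum unique ergodicity for Eisenstein series on $\PSL(2,\Oint)\backslash\UH^n$ over totally real fields of narrow class number one. This is the second moment case of the prediction that these functions have Gaussian values. We establish the first four moments, against any compactly supported continuous test function and over every totally real field. It follows that quantum unique ergodicity holds for all bounded measurable sets, and that it holds in mean square on shrinking polydiscs exactly when one of the radii is large compared with the wavelength. We also show that the value distribution is asymptotically within $2/\sqrt n$ of the Gaussian in total variation.
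\end{abstract}

\maketitle

\section{Introduction}
The quantum unique ergodicity conjecture of Z. Rudnick and P. Sarnak \cite{RS} predicts that the mass of a Laplace eigenfunction on a hyperbolic surface spreads out evenly as the eigenvalue grows. W. Luo and P. Sarnak \cite{LS} proved the analogue for the Eisenstein series on $\PSL(2,\Z)\backslash\UH$, and D. Jakobson \cite{Ja} lifted it to the unit tangent bundle. Imaginary quadratic fields were treated by S. Koyama \cite{Ko} for class number one and by D. Kim and Y. Lee \cite{KL} in general.

Let $K$ be a totally real field of degree $n$, with ring of integers $\Oint$, discriminant $D$, regulator $R$ and class number $h_K$. Put $\Gamma=\PSL(2,\Oint)$, and let $\mu$ be the hyperbolic measure on $\ghn$. Let $\chi$ be a unitary character of the group of fractional ideals such that
\begin{align}\label{chi}
\chi((a))=\prod_{j=1}^n|a_j|^{2i\rho_j},\qquad \rho_1+\dots+\rho_n=0,
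\end{align}
where $a_1,\dots,a_n$ are the conjugates of $a$. The associated Eisenstein series is the meromorphic continuation of
\begin{align*}
E(z,s,\chi)=\sum_{(c:d)\in\mathbf{P}^1(K)}\chi(c\Oint+d\Oint)N(c\Oint+d\Oint)^{2s}\prod_{j=1}^n\left(\frac{y_j}{|c_jz_j+d_j|^2}\right)^{s+i\rho_j}.
\end{align*}
For $h_K=1$ these are the series $E(z,s,m)$, $m\in\Z^{n-1}$, of \cite{Tr}. Put
\begin{align*}
d\mu_{\chi,t}=|E(z,1/2+it,\chi)|^2d\mu,\qquad \Theta=\frac{(2\pi)^n n h_KR}{2D\zeta_K(2)}.
\end{align*}
For narrow class number one and fixed $\chi$, J. L. Truelsen \cite{Tr} proved that
\begin{align}\label{que}
\frac1{\log t}\int_\ghn F\,d\mu_{\chi,t}\to\Theta\int_\ghn F\,d\mu
\end{align}
for $F\in C_c(\ghn)$, and deduced equidistribution on compact Jordan measurable sets. (See Section \ref{secque} for the value of the constant.)

There is a number $c_t$ of modulus one for which
\begin{align*}
\E(z)=\frac{c_tE(z,1/2+it,\chi)}{\sqrt{\Theta\log t}}
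\end{align*}
is real. For $K=\Q$, D. Hejhal and B. Rackner \cite{HR} conjectured that $\E$ becomes distributed like a standard Gaussian on every compact region, and (\ref{que}) is the second moment of this prediction. Still for $K=\Q$, the third moment is due to B. Huang \cite{Hua}, and the sharp upper bound for the fourth to F. Spinu \cite{Sp} and P. Humphries \cite{Hum}. G. Djankovi\'c and R. Khan \cite{DK1,DK2} evaluated the fourth moment over the whole surface, after regularization or truncation. For cusp forms on the modular surface see H. Ki \cite{Ki} and the recent preprint \cite{RW}.

In this paper $K$ is an arbitrary totally real field. All limits are taken as $t\to\infty$, and $\chi$ may vary with $t$ subject to $|\rho_j|\le t/2$ for all $j$.

\begin{theorem}\label{moments}
Let $F\in C_c(\ghn)$ and $(m_1,m_2,m_3,m_4)=(0,1,0,3)$. Then
\begin{align*}
\int_\ghn F\E^k\,d\mu\to m_k\int_\ghn F\,d\mu
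\end{align*}
for $k=1,2,3,4$. In particular
\begin{align*}
\frac{1}{(\log t)^2}\int_\ghn F(z)|E(z,1/2+it,\chi)|^4d\mu(z)\to3\Theta^2\int_\ghn F\,d\mu.
\end{align*}
\end{theorem}

This removes the regularity assumptions from Truelsen's two theorems:

\begin{theorem}\label{measurable}
The limit (\ref{que}) holds for every compactly supported $F\in L^2(\ghn)$. In particular
\begin{align*}
\frac{\mu_{\chi,t}(A)}{\mu_{\chi,t}(B)}\to\frac{\mu(A)}{\mu(B)}
\end{align*}
for all measurable, relatively compact $A,B\subset\ghn$ with $\mu(B)\neq0$.
\end{theorem}

We can also determine exactly how far the sets may shrink, on average over their position. For $r\in[0,1]^n$ let $M_rF(z)$ be the mean of $F$ over the product of the hyperbolic discs with centres $z_j$ and radii $r_j$. A disc of radius $0$ is a point.

\begin{theorem}\label{planck}
Let $r\in[0,1]^n$ depend on $t$. Then $M_r(\E^2)\to1$ in $L^2$ of every compact subset of $\ghn$ if and only if $t\max_jr_j\to\infty$.
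\end{theorem}

Thus the mass is asymptotically correct on most two-dimensional discs in the $2n$-dimensional space $\ghn$ which lie in a single factor and are many wavelengths across. For $K=\Q$ and radii $t^{-\delta}$ with $\delta<1$, equidistribution on almost every disc was proved in \cite{Hum}.

We do not prove the Gaussian law itself for any fixed field. We do prove it up to an error which tends to zero with the degree:

\begin{theorem}\label{gauss}
Let $A\subset\ghn$ be measurable and relatively compact with $\mu(A)\ne0$. Then
\begin{align*}
\limsup_{t\to\infty}\ \sup_{I}\left|\frac{\mu(\{z\in A\mid\E(z)\in I\})}{\mu(A)}-\frac1{\sqrt{2\pi}}\int_Ie^{-x^2/2}dx\right|\le\frac2{\sqrt n},
\end{align*}
where $I$ runs over all Borel subsets of $\R$.
\end{theorem}

Like Ki \cite{Ki}, we insert the Fourier expansion into the fourth moment and use the oscillation of the Whittaker functions. Four unit vectors in the plane with sum zero form two opposite pairs, an observation familiar from \cite{Fe}, and this brings the trivial estimate within $t^\epsilon$ of the truth. For $n>1$ the four frequencies may pair off differently at different real places. Only $3$ of the $3^n$ patterns should contribute, so we need a power saving for all the others. We bound them by a box norm of the Fourier coefficients, in the spirit of \cite{Go}. We then express this norm through Hecke operators applied to a Poincar\'e series supported on a thin tube. The saving comes from the subconvexity theorem of P. Michel and A. Venkatesh \cite{MV}, supplemented on the continuous spectrum by the amplifier of H. Iwaniec and P. Sarnak \cite{IS}.

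\section{Notation and Terminology}
We regard $K$ as a subset of $\R^n$, and we multiply and divide vectors coordinatewise. For $x\in\R^n$ put
\[
N(x)=\prod_j|x_j|,\qquad\|x\|=\max_j|x_j|,\qquad e(x)=\exp\Bigl(2\pi i\sum_jx_j\Bigr).
\]
The different is $\D$. The lattice $\D^{-1}$ is dual to $\Oint$ and has covolume $D^{-1/2}$. The denominator of $r\in K$ is the ideal $(\Oint+r\Oint)^{-1}$. We set
\[
t_j=t+\rho_j,\quad\bt=(t_1,\dots,t_n),\quad T=N(\bt)\asymp t^n,\quad|x|^{i\bt}=\prod_j|x_j|^{it_j},
\]
and $\omega(\fa)=\chi(\fa)N(\fa)^{2it}$. Thus $\omega((a))=|a|^{2i\bt}$.

Let $\epsilon>0$ be sufficiently small and put $Z=t^\epsilon$. The letters $C$ and $\delta$ denote positive constants which may change from line to line but do not depend on $\epsilon$. We write $X\prec Y$ for $X\ll_\epsilon Z^CY$. A quantity is \emph{negligible} if it is $O(t^{-k})$ for every $k$, and we often omit negligible terms. A smooth function depending on $t$ is \emph{flat} if it is supported in a fixed compact subset of its domain and its derivatives of order $k$ are $O_k(Z^{C(k+1)})$. By Fourier series, a flat function of two groups of variables is, up to a negligible error, a sum of $\prec1$ products of flat functions of the separate groups.

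We use three elementary facts without comment. A box of volume $v$ with sides parallel to the axes contains $O(1+v/N(\fq))$ points of any translate of a fractional ideal $\fq$. An integral ideal of norm $t^{O(1)}$ has $\prec1$ divisors. An ideal has $\prec1$ generators whose coordinates all lie between $t^{-C}$ and $t^C$ in absolute value.

\section{The Hecke $L$-function}
We write $L(s,\pi)=\sum\lambda_\pi(\fm)N(\fm)^{-s}$ for the $L$-function of an automorphic representation $\pi$, and $C(\pi)$ for its analytic conductor. The following is \cite{MV} Theorem 1.1.

\begin{theorem}\label{mv}
There is $\delta_0\in(0,1/4)$ such that $L(1/2,\pi)\ll_KC(\pi)^{1/4-\delta_0}$ for all unitary Hecke characters $\pi$ of $K$ and all unitary cuspidal automorphic representations $\pi$ of $\GL(2)$ over $K$.
\end{theorem}

The zero-free region of M. Coleman \cite{Co} is uniform in the exponents of the Gr\"ossencharacter, which for $\chi$ are $O(t)$. It shows that for some $c>0$ and large $t$ we have $L(s,\overline\omega)\ne0$ when $|\Im(s)|\le t$ and $\Re(s)\ge1-c(\log t)^{-2/3}(\log\log t)^{-1/3}$. Put $L_1=L(1,\overline\omega)$.

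\begin{corollary}\label{logder}
For $\Re(s)\ge1$ and $|s-1|\le1$ we have $(L'/L)(s,\overline\omega)\ll(\log t)^{3/4}$. Moreover $1/\log t\ll|L_1|\ll\log t$.
\end{corollary}
\begin{proof}
In the region of half the width, the partial fraction expansion gives $L'/L\ll(\log t)^2$. Smooth the Dirichlet series of $L'/L$ by $e^{-N(\fm)/X}$ with $\log X=(\log t)^{3/4}$. Moving the contour into that region shows that this changes its value by $O(1)$, and the smoothed series is $O(\log X)$. It follows that $|L_1|\asymp|L(1+1/\log t,\overline\omega)|$, and the Euler product gives the second claim.
\end{proof}

We also need cancellation in short pieces of the Dirichlet series.

\begin{lemma}\label{vdc}
For each $\sigma>0$ there is $\delta>0$ with the following property. If $\fq$ is a fractional ideal, $X\gg t^\sigma N(\fq)^{1/n}$, $l_0\in\R^n$ and $w$ is flat on $(\R^\times)^n$, then
\[
\sum_{l\in l_0+\fq}w(l/X)|l|^{\pm2i\bt}\prec t^{-\delta}X^n/N(\fq).
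\]
\end{lemma}
\begin{proof}
By Minkowski's theorem there is $q\in\fq$ with all $|q_j|\asymp N(\fq)^{1/n}$. Put $P=X/N(\fq)^{1/n}$. The sum splits into $O(P^{n-1})$ progressions $l+xq$, with $x$ in an interval of length $O(P)$ on which $|l_j+xq_j|\asymp X$. For even $k\geq 2$ the $k$-th derivatives of the functions $t_j\log|l_j+xq_j|$ are all negative, so their sum has size $\Lambda=tP^{-k}$. Van der Corput's estimate (\cite{Ti} Theorem 5.13) and partial summation bound each progression by
\[
\prec P\bigl(\Lambda^{1/(2^k-2)}+P^{-4/2^k}\Lambda^{-1/(2^k-2)}\bigr).
\]
Take the least even $k\ge2$ with $\Lambda\le P^{-1/2}$, which is bounded in terms of $\sigma$. If $k=2$ the second term in the bracket is $t^{-1/2}$. If $k\ge4$ then $\Lambda>P^{-5/2}$, and it is at most a negative power of $P$.
\end{proof}

\section{Hecke Operators}
Let $G=\GL(2,\R)^n$, let $\mathcal K=\GL(2,\widehat\Oint)$ have volume one, and put
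\[
\mathcal Y=\GL(2,K)\backslash\GL(2,\mathbf A_K)/\mathcal K.
\]
We do not divide by the centre. Let ${\rm M}_\fm$ be the set of matrices over $\widehat\Oint$ whose determinant generates $\fm$, and let $T_\fm P(g)=\int_{{\rm M}_\fm}P(gx^{-1})dx$. The orthogonal complement in $L^2(\mathcal Y)$ of the functions of $\det g$ is a direct integral of unitary automorphic representations $\pi$, each of them cuspidal or induced from two unitary Hecke characters (see \cite{GJ}). On $\pi$ the operator $T_\fm$ acts by $N(\fm)^{1/2}\overline{\lambda_\pi(\fm)}$, and $\lambda_\pi(\fm)\ll N(\fm)^{1/8}$ by \cite{BB}. Let $\Pi$ be the projection onto the part of the continuous spectrum where all archimedean parameters of both characters are at most $Z^C$, with $C$ sufficiently large.

Let $\fa,\fa'$ belong to a fixed finite set of fractional ideals. Let $\Lambda$ be the set of invertible matrices with first row in $\fa\oplus\fa$ and second row in $\fa'\oplus\fa'$. Choose a diagonal finite adelic matrix $\sigma$ whose entries generate $\fa$ and $\fa'$, scalar if $\fa=\fa'$. For $\Phi\in C_c^\infty(G)$ we define a function on $G$ and a function on $\mathcal Y$ by
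\[
\Sigma_\Phi(g)=\sum_{M\in\Lambda}\Phi(Mg),\qquad P_\Phi(g)=\sum_{\gamma\in\GL(2,K)}(\Phi\otimes1_{\sigma\mathcal K})(\gamma g).
\]
Applying $T_\fm$ to $P_\Phi$ replaces $\sigma\mathcal K$ by $\sigma{\rm M}_\fm$. The Lie algebra of $G$ acts by differentiation on the right. We write $I_j$ for the identity matrix in its $j$-th factor, and $\Omega_j$ for the Casimir operator of the $j$-th copy of $\SL(2,\R)$.

\begin{proposition}\label{hecke}
Let $\Phi$ be supported on matrices $M$ such that $N(\det M)\asymp X\gg1$ and the entries of $M^{\pm1}$ are $O(t^C)$. Assume that the integrals of $\Phi$ over the cosets of $\SL(2,\R)^n$ are negligible. Assume also that for some $H\in[1,t^2]^n$ and $\vartheta\in\{0,1\}$, and all $j$ and $k$,
\[
\Omega_j^k\Phi\ll_kZ^{C(k+1)}H_j^{2k},\qquad(I_j+4i\vartheta t_j)^k\Phi\ll_kZ^{C(k+1)}.
\]
Let $\mathcal C\subset G$ be a fixed compact set. If $\vartheta=1$ and $H=(1,\dots,1)$, then
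\begin{align}\label{hecke1}
\|\Sigma_\Phi\|_{L^2(\mathcal C)}\prec XT^{1/2-2\delta_0}\|P_\Phi\|.
\end{align}
If $\vartheta=0$, then
\begin{align}\label{hecke0}
\|\Sigma_\Phi\|_{L^2(\mathcal C)}\prec X\min\bigl(N(H)^{1/2-2\delta_0},X^{5/8}\bigr)\|P_\Phi\|+X^{3/2}\|\Pi P_\Phi\|.
\end{align}
Both estimates hold up to negligible terms.
\end{proposition}
\begin{proof}
For a fixed $V\in C_c^\infty(\R_+)$ equal to $1$ on a long enough interval, $\Sigma_\Phi$ agrees on $\mathcal C$ with $\mathcal TP_\Phi$, where $\mathcal T=\sum_\fm V(N(\fm)/X)T_\fm$. So it suffices to bound $\|\mathcal TP_\Phi\|$.

The operator $\mathcal T$ has norm $t^{O(1)}$, and by assumption the projection of $P_\Phi$ to the functions of the determinant is negligible. Taking $k$ large, we may also discard all $\pi$ except those on which $\Omega_j\prec H_j^2$ and $I_j+4i\vartheta t_j\prec1$ for all $j$. These have $C(\pi)\prec T^2$ in the first case and $C(\pi)\prec N(H)^2$ in the second. The eigenvalue of $\mathcal T$ on $\pi$ is the conjugate of
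\[
\sum_\fm V(N(\fm)/X)N(\fm)^{1/2}\lambda_\pi(\fm)=\frac1{2\pi i}\int_{(2)}L(s,\pi)\widetilde V(s+1/2)X^{s+1/2}ds,
\]
where $\widetilde V$ is the Mellin transform. The left side is $O(X^{13/8})$, and it is $\prec X^{3/2}$ on the continuous spectrum. On the right we move to $\Re(s)=1/2$, where Theorem \ref{mv} gives $O(XC(\pi)^{1/4-\delta_0})$.

Poles with $|\Im(s)|\ge Z$ contribute negligibly. A lower pole requires an inducing character $|\cdot|^{i\tau}$ with $|\tau|<Z$. In the first case this is impossible, since both characters have parameters of size $t$. In the second case the bound on the $I_j$ places $\pi$ in the range of $\Pi$.
\end{proof}

We use the coordinates
\begin{align}\label{coord}
M=\begin{pmatrix}a&ax\\a'&a'x'\end{pmatrix},\qquad dM=\frac{da\,da'}{N(aa')}\frac{dx\,dx'}{N(x'-x)^2}
\end{align}
on $G$. Let $A>0$, and let $H,Y\in\R^n$ satisfy $Z\le H_j\prec t$ and $t^{-C}\le|Y_j|\prec1$. Consider the tube $\mathcal R\subset G$ defined by
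\begin{align}\label{tube}
|a_j|\asymp|a_j'|\asymp A,\qquad x_j\ll\frac1{H_j},\qquad\frac{x_j'-x_j}{Y_j}-1\ll\frac1{H_j},
\end{align}
with fixed implied constants. Its volume is of the order $v=N(H)^{-2}N(Y)^{-1}$.

\begin{proposition}\label{count}
Let $\fa=\fa'$ and $|\Phi|\prec1_{\mathcal R}$. Put $\kappa=N(H)^{-3/2}N(Y)^{-1}$ and $L=N(H)^{1/14}$. Then
\[
\|P_\Phi\|^2\prec v(1+\kappa),\qquad\|\Pi P_\Phi\|^2\prec v(L^{-1}+L^6\kappa).
\]
\end{proposition}
\begin{proof}
Let $N(\fm)\asymp N(\fm')\ll L^2$. Unfolding gives
\[
\langle T_\fm P_\Phi,T_{\fm'}P_\Phi\rangle\prec\sum_{\gamma\in\GL(2,K)}\vol(\gamma{\rm M}_\fm\cap{\rm M}_{\fm'})\,\vol(\gamma\mathcal R\cap\mathcal R).
\]
Comparing prime by prime, the first volume is $\prec N(\fm+\fm')$. If $\gamma$ contributes, then its entries lie in $\fm^{-1}$ and those of $\gamma^{-1}$ lie in $\fm'^{-1}$. Its determinant generates $\fm'\fm^{-1}$ and has size $\asymp1$ at each place, so it takes $O(1)$ values. The entries of a contributing diagonal $\gamma$ have size $\asymp1$ at each place and generate ideals between $\fm'$ and $\fm^{-1}$. Hence there are $\prec1$ diagonal $\gamma$.

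Suppose that $M$ and $\gamma M$ lie in $\mathcal R$, and mark the coordinates of $\gamma M$ by a tilde. Then $\tilde a=\gamma_{11}a+\gamma_{12}a'$, $\tilde a'=\gamma_{21}a+\gamma_{22}a'$ and
\[
\tilde x-x=\gamma_{12}(x'-x)a'/\tilde a,\qquad\tilde x'-x'=-\gamma_{21}(x'-x)a/\tilde a'.
\]
So $\gamma_{12},\gamma_{21}\prec1/|H_jY_j|$ at the place $j$. Comparing determinants gives $\tilde a\tilde a'=aa'\det\gamma\,(1+O(1/H_j))$ there. With $q=a/a'$ this reads
\begin{align}\label{quadr}
\gamma_{11}\gamma_{21}q^2+2\gamma_{12}\gamma_{21}q+\gamma_{12}\gamma_{22}\ll1/H_j.
\end{align}
If $\gamma_{21}=0$, then $|\gamma_{22}|\asymp1$ at each place, so $N(\gamma_{12})\ll1/N(H)$ and therefore $\gamma_{12}=0$. The same holds with the two rows exchanged. Thus $\gamma_{12}\gamma_{21}\ne0$ unless $\gamma$ is diagonal.

A quadratic polynomial with a coefficient of size $\beta$ is $O(\alpha)$ on a part of measure $O(\sqrt{\alpha/\beta})$ of any bounded interval. So (\ref{quadr}) gives
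\[
\vol(\gamma\mathcal R\cap\mathcal R)\ll vN(H\gamma_{12}\gamma_{21})^{-1/2}.
\]
Given $\gamma_{12}$, $\gamma_{21}$ and $\det\gamma$, there are $\prec1$ choices of the diagonal with $\gamma_{11}\gamma_{22}\ne0$. If $\gamma_{11}\gamma_{22}=0$ then all entries are bounded, and there are $O(N(\fm))$ choices. The sum of $N(\gamma_{12})^{-1/2}$ over the allowed $\gamma_{12}$ is $\prec N(\fm)N(HY)^{-1/2}$, and likewise for $\gamma_{21}$. Altogether
\begin{align}\label{inner}
\langle T_\fm P_\Phi,T_{\fm'}P_\Phi\rangle\prec vN(\fm+\fm')\bigl(1+N(\fm)^3\kappa\bigr).
\end{align}
The first claim is the case $\fm=\fm'=\Oint$.

The spectrum in the range of $\Pi$ is induced from pairs $\psi_1|\cdot|^{i\tau_1},\psi_2|\cdot|^{i\tau_2}$, with $\prec1$ choices of $\psi_1,\psi_2$ and with $\tau_1,\tau_2\prec1$. Cut it into $\prec1$ pieces on which the $\psi_i$ are fixed and the $\tau_i$ vary by at most $(\log t)^{-2}$. On a piece, $\lambda_\pi(\fp)$ and $\lambda_\pi(\fp^2)$ vary by $o(1)$ for all primes with $L\le N(\fp)\le2L$. Also $|\lambda_\pi(\fp)^2-\lambda_\pi(\fp^2)|=1$. Hence there are $k\in\{1,2\}$ and $|x_\fp|\le1$ such that the eigenvalues of
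\[
\mathcal A=\sum_{L\le N(\fp)\le2L}x_\fp N(\fp)^{-k/2}T_{\fp^k}
\]
on the piece have modulus $\gg L/\log L$. By (\ref{inner}) we have $\|\mathcal AP_\Phi\|^2\prec v(L+L^8\kappa)$, and the second claim follows.
\end{proof}

\section{The Eisenstein Series}
Identify $\theta\in\R/2\pi\Z$ with the line through $(\cos(\theta/2),-\sin(\theta/2))$. A smooth function $f$ on $(\R/2\pi\Z)^n$ then becomes a function of $n$ non-zero row vectors. For $g\in\SL(2,\R)^n$ put
\[
E_f(g,s)=\sum_{(c:d)}\chi(c\Oint+d\Oint)N(c\Oint+d\Oint)^{2s}f((c,d)g)\prod_{j=1}^n|(c_j,d_j)g_j|^{-2s-2i\rho_j},
\]
where the bars denote Euclidean length. This is left invariant under $\SL(2,\Oint)$. It continues meromorphically, without poles on $\Re(s)=1/2$ (see \cite{GJ}, and \cite{La} for smooth $f$). Let $g_z$ be the upper triangular element with positive diagonal which carries $(i,\dots,i)$ to $z$. Then $E_1(g_z,s)=E(z,s,\chi)$.

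Fix a square root $c_0$ of $\omega(\D)$, and for $0\ne l\in\D^{-1}$ define
\begin{align}\label{lambda}
\lambda(l)=c_0|l|^{i\bt}\sum_{\fc\mid l\D}\overline\omega(\fc).
\end{align}
The terms $\fc$ and $l\D\fc^{-1}$ are conjugate, so $\lambda$ is real. It is also even. Apply Poisson summation to the terms $(c:d)=(1:r)$ and sum the resulting Ramanujan sums. This shows that for $l\neq0$ the coefficient of $e(lx)$ in $E_f(g_z,1/2+it)$ is
\begin{align}\label{fourier}
\frac{\lambda(l)\sqrt{N(y)}}{c_0L_1\sqrt D}\,|ly|^{-i\bt}\int_{\R^n}f(\theta)\prod_{j=1}^n(1+v_j^2)^{-1/2-it_j}e(-lyv)\,dv,
\end{align}
where $v_j=-\tan(\theta_j/2)$. For $f=1$ the integral, together with the factor $|ly|^{-i\bt}$, equals $\prod_j2\pi^{1/2+it_j}K_{it_j}(2\pi|l_j|y_j)/\Gamma(1/2+it_j)$. We let $c_t$ have modulus one and the same argument as $c_0L_1\prod_j\pi^{-it_j}\Gamma(1/2+it_j)$, and put
\[
\E_f(g)=\frac{c_tE_f(g,1/2+it)}{\sqrt{\Theta\log t}},\qquad\M=\pi^{-n}D\Theta|L_1|^2\log t.
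\]
Note that $\M^{\pm1}\prec1$. The imaginary part of $\E=\E_1$ is a $\Gamma$-invariant eigenfunction independent of $x$. It is therefore constant, and hence zero.

For $0<|u|<1$ let
\[
\phi(u)=\log\frac{1+\sqrt{1-u^2}}{|u|}-\sqrt{1-u^2},\qquad\text{so that}\quad u\phi'(u)=-\sqrt{1-u^2}.
\]
A \emph{wave sum} with signs $\varsigma\in\{\pm1\}^n$ and amplitude $w$ assigns to a function $\alpha$ on $\D^{-1}$ the function
\[
S[\alpha](z)=\sqrt{\frac{N(y)}{T\M}}\sum_{l\in\D^{-1}}\alpha(l)w(u)\exp\Bigl(i\sum_j\varsigma_jt_j\phi(u_j)\Bigr)e(lx),\qquad u=\frac{2\pi ly}{\bt}.
\]
The amplitude may depend on $t$, but it must stay in a bounded subset of $C_c^\infty$ of one component of $\{u\mid0<|u_j|<1\text{ for all }j\}$. The point $z$ always lies in a fixed compact set, so only terms with $|l_j|\asymp t$ occur. For real and even $\alpha$, the conjugate of $S[\alpha]$ is the wave sum with signs $-\varsigma$ and amplitude $\overline{w(-u)}$.

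\begin{lemma}\label{wkb}
Let $f$ stay in a bounded subset of $C_c^\infty$ of one component of the set where all $\sin\theta_j\cos\theta_j\ne0$. Then $\E_f(g_z)$ differs negligibly from a wave sum $S[\lambda](z)$, where $\varsigma_j$ is the sign of $\cos\theta_j$ and
\[
w(\sin\theta)=f(\theta)\prod_je^{-i\pi\varsigma_j/4}|\cos\theta_j|^{-1/2}+O(1/t).
\]
\end{lemma}
\begin{proof}
The term $(c:d)=(0:1)$ vanishes. The rest of the zeroth coefficient is $t^{O(1)}$ times the integral in (\ref{fourier}) with $l=0$, which has no stationary point.

For $l\ne0$ the phase in (\ref{fourier}) at the place $j$ is
\[
-t_j\bigl(\log|t_ju_j/2\pi|+\log(1+v_j^2)+u_jv_j\bigr).
\]
It is stationary exactly when $u_j=\sin\theta_j$. There its value is $t_j(\varsigma_j\phi(u_j)+1-\log(t_j/\pi))$ and its second derivative is $-2t_j\cos\theta_j/(1+v_j^2)$. We apply stationary phase, and integrate by parts for those $u$ which give no stationary point near the support. By Stirling's formula $c_t$ cancels the constant phases, up to $O(1/t)$.
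\end{proof}

The next lemma is the Rankin--Selberg computation which underlies \cite{LS} and \cite{Tr}.

\begin{lemma}\label{second}
Uniformly for $w$ in a bounded subset of $C_c^\infty((\R^\times)^n)$ we have
\[
\sum_{l\in\D^{-1}}\lambda(l)^2w(l/t)=t^n\M\left(\int_{\R^n}w(u)du+o(1)\right).
\]
\end{lemma}
\begin{proof}
Fourier inversion on the id\`ele class group gives
\[
\sum_{l\D=\fm}w(l/t)=\sum_\psi\frac1{2\pi i}\int_{(2)}\widetilde w(s,\psi)t^{ns}\psi(\fm)N(\fm)^{-s}ds.
\]
Here $\psi$ runs over the characters of the form (\ref{chi}), and $\widetilde w$ is entire in $s$ and decays rapidly in $\Im(s)$ and in the exponents of $\psi$. Let $\zeta_{-1}=2^{n-1}h_KR/\sqrt D$ be the residue of $\zeta_K$. Summing over $\fm$ and comparing with a lattice point count shows that $\zeta_{-1}\widetilde w(1,1)=\sqrt D\int w$.

With the weights $\lambda^2$ the Dirichlet series is
\[
\frac{L(s,\psi)^2L(s,\psi\omega)L(s,\psi\overline\omega)}{L(2s,\psi^2)}.
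\]
We move to $\Re(s)=1/2$, where Theorem \ref{mv} gives $O(T^{1-2\delta_0})$. The poles at $1\pm2it$ contribute negligibly. By Corollary \ref{logder} the double pole at $s=1$, $\psi=1$ contributes
\[
\frac{t^n|L_1|^2}{\zeta_K(2)}\left(\zeta_{-1}^2\widetilde w(1,1)\,n\log t+O\bigl((\log t)^{3/4}\bigr)\right).
\]
Finally $n\zeta_{-1}\sqrt D/\zeta_K(2)=\pi^{-n}D\Theta$.
\end{proof}

\section{The Fourier Coefficients}
The small divisors in (\ref{lambda}) create correlations between different $l$, but they carry little mass. We therefore remove them, as is done for the divisor function in \cite{MSTT}. Fix $0<\eta<1/1000$ and put $Q=t^\eta$. From now on $\delta$ may depend on $\eta$. Let $V_1\in C_c^\infty((-2,2))$ be real and equal to $1$ on $[-1,1]$, and define
\[
\lambda^\sharp(l)=2\Re\Bigl(c_0|l|^{i\bt}\sum_{\fc\mid l\D}\overline\omega(\fc)V_1\Bigl(\frac{\log N(\fc)}{\log Q}\Bigr)\Bigr),\qquad\lambda^\flat=\lambda-\lambda^\sharp.
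\]
Both functions are real and even, and they are $\prec1$ for $\|l\|\ll t$.

\begin{lemma}\label{sharp}
Let $w$ be as in Lemma \ref{second}, let $S$ be a wave sum and let $\mathcal C\subset\UH^n$ be compact. For $t$ large in terms of $\eta$ we have
\[
\sum_l\lambda^\sharp(l)^2|w(l/t)|\ll\eta T\M,\qquad\|S[\lambda^\sharp]\|_{L^4(\mathcal C)}\ll\eta^{1/2},
\]
with implied constants independent of $\eta$.
\end{lemma}
\begin{proof}
Detect the condition $\fc\mid l\D$ by additive characters. The sum over $\fc$ becomes $\sum_{r\in K/\Oint}\nu^\sharp(r)e(lr)$, where for $r$ of denominator $\fq$
\[
\nu^\sharp(r)=\sum_{\fq\mid\fc}\frac{\overline\omega(\fc)}{N(\fc)}V_1\Bigl(\frac{\log N(\fc)}{\log Q}\Bigr)=\int_\R\widetilde V_1(\xi)\frac{\overline\omega(\fq)}{N(\fq)^{1+s}}L(1+s,\overline\omega)\,d\xi.
\]
Here $s=(1+i\xi)/\log Q$, and $\widetilde V_1$ is a fixed Schwartz function. By Corollary \ref{logder} the ratio $L(1+s,\overline\omega)/L_1$ is $1+o(1)$ for $|\xi|\le(\log t)^{1/5}$, and it is always $O((\log t)^2)$. So $\nu^\sharp(r)\ll|L_1|/N(\fq)$. As $\nu^\sharp(r)=0$ for $N(\fq)>Q^2$, we get
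\begin{align}\label{sharpsum}
\sum_{r\in K/\Oint}|\nu^\sharp(r)|^2\ll|L_1|^2\log Q\ll\eta\M.
\end{align}
Distinct points of $K$ in the support of $\nu^\sharp$ satisfy $N(r-r')\ge Q^{-4}$. The first claim follows by Poisson summation, after replacing $|w|$ by a smooth majorant.

Next we apply Poisson summation and stationary phase to the two parts of $S[\lambda^\sharp]$ which contain $|l|^{\pm i\bt}$. Each of them becomes
\[
\M^{-1/2}\sum_{r\in K}b_r(z)e^{i\psi_r(z)}+O(t^{-1/2}).
\]
Here $r$ lies in a fixed bounded set, and all derivatives of $b_r$ are $O(|\nu^\sharp(r)|)$. The stationary point $u=\sin\theta$ is non-degenerate. It is given by $(x_j+r_j)/y_j=-\tan(\theta_j/2)$ for the upper sign and by $(x_j+r_j)/y_j=\cot(\theta_j/2)$ for the lower, with each $\theta_j$ in a fixed quadrant. The gradient of $\psi_r$ in $z_j$ is $(t_j/y_j)(\sin\theta_j,-\cos\theta_j)$, and the higher derivatives are $O(t)$.

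For complex numbers $\zeta_i$ of modulus one with elementary symmetric functions $e_i$, we have $|e_3|=|e_1|$ and hence
\begin{align}\label{four}
|(\zeta_1+\zeta_2)(\zeta_1+\zeta_3)(\zeta_1+\zeta_4)|=|\zeta_1^2e_1+e_3|\le2|\zeta_1+\zeta_2+\zeta_3+\zeta_4|.
\end{align}
Distinct $r$ differ by $\gg Q^{-4}$ in every coordinate. By (\ref{four}) the gradient of $\psi_r+\psi_{r'}-\psi_{r''}-\psi_{r'''}$ is therefore $\gg tQ^{-8}$, unless $(r'',r''')$ is a permutation of $(r,r')$. After integration by parts only these terms remain in the fourth moment, and (\ref{sharpsum}) bounds them by $O(\eta^2)$.
\end{proof}

For a fractional ideal $\fa$ and a flat function $U$ on $(\R^\times)^n$, we define a \emph{divisor sum of length $A$} by
\begin{align}\label{pdef}
p(l)=\sum_{\substack{ab=l\\a\in\fa,\ b\in(\fa\D)^{-1}}}U(a/A)|a|^{-2i\bt}=\sum_{r\in K/\Oint}\nu(r)e(lr).
\end{align}
The second form follows from orthogonality, with the even function
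\begin{align}\label{nudef}
\nu(r)=N(\fa)\sum_{\substack{a,d\in\fa\\d/a=r}}\frac{U(a/A)|a|^{-2i\bt}}{N(a)}.
\end{align}
The ideal $\fa$ always lies in a fixed finite set.

\begin{lemma}\label{flat}
For $l/t$ in a fixed compact subset of $(\R^\times)^n$, the function $\lambda^\flat(l)$ is, up to a negligible error, a sum of $\prec1$ terms $w(l/t)|l|^{i\bt}p(l)$ and their conjugates. Here $w$ is flat and $p$ is a divisor sum whose length satisfies
\begin{align}\label{range}
t^{\eta/n}\ll A\ll t^{1/2}.
\end{align}
For any two divisor sums with lengths in this range, and $h\in\D^{-1}$ with $\|h\|\le t^2$,
\begin{align}\label{diag}
\sum_{r\in K/\Oint}\nu(r)\overline{\nu'(r)}e(hr)\prec\begin{cases}1&\text{if }h=0,\\t^{-\delta}&\text{if }h\ne0.\end{cases}
\end{align}
\end{lemma}
\begin{proof}
Choose a smooth real $V_2$ with $V_2(x)+V_2(1/x)=1$ and $V_2(x)=1$ for $x\le1/2$. By the symmetry of (\ref{lambda}), $\lambda^\flat$ is given by the formula for $\lambda^\sharp$ with the weight
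\[
V_2\bigl(N(\fc)N(l\D)^{-1/2}\bigr)-V_1(\log N(\fc)/\log Q).
\]
This weight vanishes unless $Q\le N(\fc)\ll T^{1/2}$. Write $\fc=a\fa^{-1}$ with $\fa$ in a set of ideal class representatives. Insert a smooth partition of unity for the action on $a$ of the group generated by $\Oint^\times$ and $2$. Separating $a/A$ from $l/t$ gives the first claim.

If $r$ has denominator $\fq$, then (\ref{nudef}) is a sum over $a\in\fa\fq$. Thus $\nu(r)$ depends only on $\fq$, vanishes unless $N(\fq)\ll A^n$, and is $\prec1/N(\fq)$. This settles $h=0$. For $N(\fq)\le Q^{1/2}$, Lemma \ref{vdc} gives $\nu(r)\prec t^{-\delta}/N(\fq)$. The sum of $e(hr)$ over the classes of denominator $\fq$ is at most $\sum_{\fc\mid\fq,\ \fc\mid h\D}N(\fc)$ in modulus. Summing over $\fq$ for each $\fc\mid h\D$, we obtain $\prec t^{-\delta}+Q^{-1/2}$.
\end{proof}

\section{Quantum Unique Ergodicity}\label{secque}
For functions on $(\R/2\pi\Z)^n$ put
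\[
[f,f']=\frac1{(2\pi)^n}\int f(\theta)f'(\theta_1+\pi,\dots,\theta_n+\pi)\,d\theta.
\]
Let $\mathcal W(f_1,\dots,f_k)$ be $0$ for odd $k$, let it be $[f_1,f_2]$ for $k=2$, and let
\[
\mathcal W(f_1,f_2,f_3,f_4)=[f_1,f_2][f_3,f_4]+[f_1,f_3][f_2,f_4]+[f_1,f_4][f_2,f_3].
\]
These are the moments of centred Gaussians with covariances $[f_i,f_{i'}]$. All the theorems of the introduction follow from one statement on $\mathcal X=\Gamma\backslash\PSL(2,\R)^n$:

\begin{theorem}\label{wick}
Let $1\le k\le4$ and $F\in C_c^\infty(\mathcal X)$. Uniformly for $f_1,\dots,f_k$ in a bounded subset of $C^\infty((\R/2\pi\Z)^n)$ we have
\[
\int_{\mathcal X}F\,\E_{f_1}\cdots\E_{f_k}\,dg=\mathcal W(f_1,\dots,f_k)\int_{\mathcal X}F\,dg+o(1).
\]
\end{theorem}

For $h_K=1$ our $\Theta$ is $2^n$ times the constant printed in the arXiv version of \cite{Tr}. In the computation there, a sum over $\Oint\setminus\{0\}$ modulo totally positive units is replaced by a sum over ideals, but each ideal occurs $2^n$ times. For $K=\Q$ we get $\Theta=6/\pi$, in agreement with \cite{HR} and \cite{DK2}.

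Theorem \ref{wick} rests on two estimates for the coefficients.

\begin{theorem}\label{shift}
If $w$ is flat on $(\R^\times)^n$ and $0\ne h\in\D^{-1}$ satisfies $\|h\|\prec1$, then
\[
\sum_{l\in\D^{-1}}\lambda^\flat(l)\lambda^\flat(l+h)w(l/t)\prec Tt^{-\delta}.
\]
\end{theorem}

Let $\gs(x)=\exp(-\pi\sum x_j^2)$. For a finitely supported $\alpha$ on $\D^{-1}$ and $H,B\in\R_+^n$ define
\begin{align*}
\|\alpha\|_{H,B}^4&=\sum_{l,h,k}\alpha(l)\overline{\alpha(l+h)\alpha(l+k)}\alpha(l+h+k)\,\gs(h/H)\gs(k/B),\\
R_\alpha(h,\xi)&=\sum_l\alpha(l-h)\overline{\alpha(l)}e(l\xi).
\end{align*}
Fourier inversion gives
\begin{align}\label{boxft}
\|\alpha\|_{H,B}^4=N(B)\sum_h\gs(h/H)\int_{\R^n}\gs(B\xi)|R_\alpha(h,\xi)|^2d\xi.
\end{align}
So this quantity is non-negative and increasing in each $H_j$. It is symmetric in $H$ and $B$, and it is unchanged if $\alpha$ is conjugated or multiplied by an additive character.

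\begin{theorem}\label{box}
Let $\alpha=Wp$, where $p$ is a divisor sum satisfying (\ref{range}) and
\[
W(u)=w(u/t)\exp\Bigl(it\sum_j\psi_j(u_j/t)\Bigr).
\]
Here $w$ is flat, and the $\psi_j$ are real functions whose derivatives of each positive order are bounded. If $H_j,B_j\ge1$ and $t\le H_jB_j\prec t$ for all $j$, then
\[
\|\alpha\|_{H,B}^4\prec T^2\min(N(H),N(B))^{-\delta}.
\]
\end{theorem}

These three results are proved in the last three sections. We first deduce the theorems of the introduction.

\begin{proof}[Proof of Theorems \ref{moments} and \ref{measurable}]
For smooth $F$, Theorem \ref{moments} is the case $f_i=1$ of Theorem \ref{wick}. In particular $\E$ is bounded in $L^4$ of each compact set. So we may pass to uniform limits of $F$ for all $k\le4$, and to $L^2$-limits for $k=2$, keeping the supports in a fixed compact set.
\end{proof}

Let $z\in\UH^n$ and $g\in\SL(2,\R)^n$. Directly from the definition, $\E(gz)=\E_{f_z}(g)$ with
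\[
f_z(\theta)=\prod_j\left(\frac{y_j}{|z_j\cos(\theta_j/2)-\sin(\theta_j/2)|^2}\right)^{1/2+it_j}.
\]
If $z_j=i+\zeta_j/t_j$ with $\zeta\in\C^n$ bounded, then in $C^\infty$ we have
\begin{align}\label{plane}
f_z(\theta)=\exp\Bigl(i\sum_j(\Re(\zeta_j)\sin\theta_j-\Im(\zeta_j)\cos\theta_j)\Bigr)+O(1/t).
\end{align}

\begin{proof}[Proof of Theorem \ref{planck}]
We may pass to subsequences. Suppose first that $t_jr_j\to R_j<\infty$ for all $j$. By (\ref{plane}) we have $[f_z,f_{z'}]=\prod_jJ_0(|\zeta_j-\zeta_j'|)+o(1)$. Let $V(R')$ be the mean of $J_0(|\zeta-\zeta'|)^2$ over pairs of points in a Euclidean disc of radius $R'$. Theorem \ref{wick} gives
\begin{align}\label{variance}
\int_\ghn F\bigl(M_r(\E^2)-1\bigr)^2d\mu\to2\prod_{j=1}^nV(R_j)\int_\ghn F\,d\mu.
\end{align}
Since $V>0$, the condition in the theorem is necessary.

Conversely, suppose that $tr_1\to\infty$, say. Fix $R'$ and put $r'=(R'/t_1,0,\dots,0)$. The operator $M_r-M_rM_{r'}$ is convolution with a measure of bounded support and total variation $o(1)$. Also $\E^2$ is locally bounded in $L^2$. Applying (\ref{variance}) to $r'$, we see that the $L^2$-norm of $M_r(\E^2-1)$ on a compact set is $O(V(R')^{1/2})+o(1)$. Finally $V(R')\to0$ as $R'\to\infty$.
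\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
We use Stein's method for eigenfunctions, following E. Meckes \cite{Me}. By approximation in $L^1$ we may replace $1_A/\mu(A)$ by a probability density $F\in C_c^\infty(\ghn)$. It is then enough to test against continuous $u:\R\to[0,1]$, uniformly in $u$. Let $u_0$ be the Gaussian mean of $u$. There is a $C^1$ solution of $\Psi'(x)-x\Psi(x)=u(x)-u_0$ with $|\Psi|\le\sqrt{\pi/2}$ and $|\Psi'|\le2$ (see \cite{NP} Theorem 3.3.1).

The function $\E$ has eigenvalue $1/4+t_j^2$ for the Laplacian in $z_j$. Put $q_j=|\nabla_j\E|^2/(1/4+t_j^2)$. Green's formula in $z_j$ gives
\[
\int F\Psi(\E)\E\,d\mu=\int F\Psi'(\E)q_j\,d\mu+O\Bigl(t^{-1}\int|\nabla_jF|q_j^{1/2}d\mu\Bigr).
\]
Differentiating $f_z$, we find that $q_j$ lifts to $\E_f^2+\E_{f'}^2$ on $\mathcal X$, with $f=i\sin\theta_j+O(1/t)$ and $f'=-i\cos\theta_j+O(1/t)$. By Theorem \ref{wick} these $2n$ functions have, up to order four, the limiting moments of independent Gaussians of variance $1/2$. So the error term above is $O(1/t)$, and $\int F(q_j-1)(q_{j'}-1)d\mu$ tends to $1$ for $j=j'$ and to $0$ otherwise. Averaging over $j$ and using the Cauchy--Schwarz inequality, we obtain
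\[
\left|\int F(u(\E)-u_0)d\mu\right|\le2\int F\Bigl|\frac1n\sum_j(q_j-1)\Bigr|d\mu+o(1)\le\frac2{\sqrt n}+o(1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{wick}}
We first reduce to wave sums. If $k_0$ is a rotation, then $\E_f(g_zk_0)=\E_{f'}(g_z)$ for a translate $f'$ of $f$, and $[\cdot,\cdot]$ is invariant under translation. For $\gamma\in\Gamma$, the rotation part of $\gamma g$ is determined by the line through $(c,d)g$, where $(c,d)$ is the bottom row of $\gamma$. Given $g$ and $k$ points of $(\R/2\pi\Z)^n$, all but finitely many bottom rows $(1,d)$ with $d\in\Z$ therefore move these points into the set where all $\sin\theta_j\cos\theta_j\ne0$. The same $\gamma$ works in a neighbourhood.

Now apply sufficiently fine partitions of unity to $F$ and the $f_i$, unfold, and fix the rotation variable. By Lemma \ref{wkb} it remains to prove that
\begin{align}\label{local}
\int_{\UH^n}F\prod_{i=1}^kS_i[\lambda]\,d\mu=\mathcal W(S_1,\dots,S_k)\int_{\UH^n}F\,d\mu+o(1)
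\end{align}
for wave sums $S_i$ with signs $\varsigma^{(i)}$ and amplitudes $w_i$, and for $F$ in a bounded subset of $C_c^\infty(\UH^n)$. Here $[S_1,S_2]=(2\pi)^{-n}\int w_1(u)w_2(-u)du$ if $\varsigma^{(1)}=-\varsigma^{(2)}$, and $[S_1,S_2]=0$ otherwise.

We begin with $k=4$ and with $\lambda^\flat$ in place of $\lambda$. For $u=2\pi ly/\bt$ put
\[
\alpha_i(l)=\lambda^\flat(l)w_i(u)\exp\Bigl(i\sum_j\varsigma_j^{(i)}t_j\phi(u_j)\Bigr),\qquad\widehat F(l_0,y)=\int_{\R^n}F(x+iy)e(l_0x)dx.
\]
The integral equals
\begin{align}\label{expand}
\frac1{(T\M)^2}\sum_{l_0}\ \sum_{a+b+c+d=l_0}\int_{\R_+^n}\widehat F(l_0,y)\alpha_1(a)\alpha_2(b)\alpha_3(c)\alpha_4(d)\,dy,
\end{align}
and we may always assume that $\|l_0\|\le Z$. Call one of the sums $a+b$, $a+c$, $a+d$ \emph{active} at $j$ if its two terms belong to wave sums with opposite signs at $j$.

\begin{lemma}\label{support}
A term of (\ref{expand}) is negligible unless, at each place $j$, exactly two sums $h,h'$ are active and $|h_jh'_j|\le Z^3t$.
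\end{lemma}
\begin{proof}
Let $u_1,\dots,u_4$ be $2\pi y_j/t_j$ times $a_j,b_j,c_j,d_j$, and put $\beta(u)=\sqrt{1-u^2}$. The derivative of the phase in $\log y_j$ is $-t_j\sum_i\varsigma_j^{(i)}\beta(u_i)$, while $\sum_iu_i=O(Z/t)$. By (\ref{four}), four unit vectors with sum zero form two opposite pairs. So by compactness the derivative has size $t$, unless two signs are positive and two negative.

In that case suppose, say, that $a+b$ and $a+c$ are active. Put $v=u_1+u_2$ and $v'=u_1+u_3$. Since $\beta$ is even,
\[
\beta(u_1)-\beta(u_2)-\beta(u_3)+\beta(u_4)=vv'\int_0^1\!\!\int_0^1\beta''(u_1-sv-s'v')\,ds\,ds'+O(Z/t).
\]
The argument of $\beta''$ stays in a compact subset of $(-1,1)$, where $\beta''\le-1$. The formula may be differentiated in $\log y_j$. If $|h_jh_j'|>Z^3t$, the first derivative of the phase thus has size $|h_jh_j'|/t$, and the higher ones are at most of this order. We integrate by parts repeatedly.
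\end{proof}

The next lemma bounds the terms in which the frequencies pair off differently at different places.

\begin{lemma}\label{cs}
Let $J\subset\{1,\dots,n\}$ and $Z\le H_j,B_j\le t^2$, with $B_j\le H_j$ for $j\in J$. Let $\mathcal V$ be a product over $j$ of factors $V(h_j/H_j)V'(h'_j/B_j)$, with $V,V'$ taken from a fixed finite subset of $C_c^\infty(\R)$. For $j\notin J$ assume that $h=a+b$ and $h'\in\{a+c,a+d\}$. For $j\in J$ assume that $\{h,h'\}=\{a+c,a+d\}$. If $\|l_0\|\le Z$ and the functions $\alpha_i\prec1$ are supported on $\|l\|\ll t$, then, up to a negligible term,
\[
\mathcal Q=\sum_{a+b+c+d=l_0}\mathcal V\,\alpha_1(a)\alpha_2(b)\alpha_3(c)\alpha_4(d)\prec\prod_{i=1}^4\|\alpha_i\|_{H,B}.
\]
\end{lemma}
\begin{proof}
Let $V_0\in C_c^\infty(\R)$ be non-negative and equal to $1$ on a long interval. Put $V_J(x)=\prod_{j\in J}V_0(x_j/H_j)$, and define $V_{J^c}$ in the same way. For $j\in J$ we have $a_j-b_j,c_j-d_j\ll H_j$ on the support of $\mathcal V$. So we may insert the factor $V_J(a-b)V_J(c-d)$.

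Fix $h=a+b$, and write the cutoffs in $a+c$ and $a+d$ as Fourier integrals. Since $d=l_0-h-c$, each resulting exponential is $e(a\xi)e(c\xi')$ times a number of modulus one which is independent of $a$ and $c$. Under the absolute value of the Fourier measure, each of $\xi$ and $\xi'$ has density $O(N(B))$, and has negligible mass outside the box $|\xi_j|\le Z/B_j$. By the Cauchy--Schwarz inequality $|\mathcal Q|^2\prec\mathcal Q_{12}\mathcal Q_{34}$, where
\[
\mathcal Q_{12}=N(B)\sum_hV_{J^c}(h)\int\gs(B\xi/Z)\Bigl|\sum_{a+b=h}\alpha_1(a)\alpha_2(b)V_J(a-b)e(a\xi)\Bigr|^2d\xi
\]
and $\mathcal Q_{34}$ is the same expression in $\alpha_3,\alpha_4$. Opening the square and integrating gives
\[
\mathcal Q_{12}\prec\sum_l\gs(l/B)\Bigl|\sum_{a,b}\alpha_1(a)\overline{\alpha_1(a+l)}\alpha_2(b)\overline{\alpha_2(b-l)}\,V_{J^c}(a+b)V_J(a-b)V_J(a-b+2l)\Bigr|.
\]
The last weight is a function of the $n$ variables $(a_j\pm b_j)/H_j$, with the minus sign for $j\in J$. It stays in a bounded subset of $C_c^\infty(\R^n)$. We write it as a Fourier integral and use the Cauchy--Schwarz inequality again:
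\[
\mathcal Q_{12}^2\prec\prod_{i=1}^2N(H)\sum_l\gs(l/B)\int\gs(H\xi/Z)|R_{\alpha_i}(l,\xi)|^2d\xi.
\]
By (\ref{boxft}) the $i$-th factor is $Z^n\|\alpha_i\|^4_{B,H/Z}\le Z^n\|\alpha_i\|^4_{H,B}$.
\end{proof}

Let $\epsilon_1>0$ be small, and let $V_*\in C_c^\infty(\R^n)$ equal $1$ on $[-1,1]^n$. Let $v_2,v_3,v_4$ be the values of $V_*(h/t^{\epsilon_1})$ at $h=a+b,a+c,a+d$. In (\ref{expand}) we insert
\begin{align}\label{split}
1=(v_2+v_3+v_4)-(v_2v_3+v_2v_4+v_3v_4-v_2v_3v_4)+(1-v_2)(1-v_3)(1-v_4).
\end{align}
For the first two groups of terms we take $\epsilon=\epsilon_1$. The second group involves $\prec T$ quadruples, so it contributes $\prec1/T$.

Consider $v_2$. If the two active sums at some place $j$ are $a+c$ and $a+d$, then their $j$-th coordinates add up to $2a_j+O(Z)$, which has size $t$. By Lemma \ref{support} one of them is $\prec1$. This leaves $\prec T^2/t$ quadruples, so the contribution is $o(1)$. Hence we may assume that $\varsigma^{(1)}=-\varsigma^{(2)}$ and $\varsigma^{(3)}=-\varsigma^{(4)}$; otherwise $[S_1,S_2][S_3,S_4]=0$ as well. For fixed $h=a+b$, $l_0$ and $y$ the sum factors as
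\[
\sum_a\alpha_1(a)\alpha_2(h-a)\sum_c\alpha_3(c)\alpha_4(l_0-h-c).
\]
In each factor the two phases cancel up to a flat function. By Theorem \ref{shift} the terms with $(h,l_0)\ne(0,0)$ contribute $\prec t^{-\delta}$ to (\ref{expand}). We fix $\epsilon_1$ so small that all these errors tend to zero. By Lemmas \ref{second} and \ref{sharp} and the Cauchy--Schwarz inequality,
\[
\sum_a\alpha_1(a)\alpha_2(-a)=\frac{T\M}{N(y)}\bigl([S_1,S_2]+O(\eta^{1/2})+o(1)\bigr).
\]
The terms $v_3$ and $v_4$ are handled in the same way. So the first group in (\ref{split}) contributes
\begin{align}\label{main}
\mathcal W(S_1,S_2,S_3,S_4)\int F\,d\mu+O(\eta^{1/2})+o(1).
\end{align}

For the last term of (\ref{split}) we take $\epsilon$ much smaller than $\epsilon_1$. At each place we apply a smooth dyadic partition of unity to one of the two active sums, with scales $X=Z,2Z,4Z,\dots\ll t$. The first piece covers a neighbourhood of $0$. By Lemma \ref{support} we may then cut off the other active sum smoothly at the scale $Z^3t/X$. This gives $\prec1$ pieces.

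Fix a piece, together with $l_0$ and $y$. After permuting $b,c,d$ we may assume that $a+b$ is active at the first place and has the smaller of the two scales there. Let $J$ be the set of places where $a+b$ is not active. For $j\notin J$ let $H_j$ be the scale of $a+b$, and for $j\in J$ let it be the larger scale. In both cases let $B_j$ be the other scale. Then $H_jB_j=Z^3t$ and $N(B)\ge B_1\ge t^{1/2}$.

If $N(H)$ is less than a small constant times $t^{\epsilon_1}$, then $J$ is empty and $v_2=1$ on the piece, so there is no contribution. Otherwise we write each $1-v_i$ as the Fourier transform of a measure of bounded total variation, and absorb the resulting characters into the $\alpha_i$. We decompose $\lambda^\flat$ by Lemma \ref{flat}, and then apply Lemma \ref{cs} and Theorem \ref{box}. The contribution to (\ref{expand}) is $\prec t^{-\delta\epsilon_1}$, which tends to zero. Thus (\ref{expand}) equals (\ref{main}).

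Taking $S_1=S_2=S$ and $S_3=S_4=\overline S$, we see that $S[\lambda^\flat]$ is locally bounded in $L^4$, with a bound independent of $\eta$ for large $t$. By Lemma \ref{sharp} and H\"older's inequality, replacing $\lambda^\flat$ by $\lambda$ costs $O(\eta^{1/2})$. Letting $t\to\infty$ and then $\eta\to0$ proves (\ref{local}) for $k=4$. In particular, for compact $\mathcal C$,
\begin{align}\label{l4}
\|S[\lambda]\|_{L^4(\mathcal C)}\ll_{\mathcal C}\|w\|_2+o(1).
\end{align}

For $k=2$ the integral over $y$ is negligible unless $\varsigma^{(1)}=-\varsigma^{(2)}$. In that case the argument given for $v_2$ applies, with one factor instead of two. For $k=1$ the integral over $x$ is negligible.

For $k=3$, split each amplitude smoothly into $O(P^n)$ bounded pieces supported on cubes of side $1/P$, with $P$ fixed. By integration by parts, a triple of pieces contributes negligibly unless the three unit vectors $(u_j,-\varsigma_j\sqrt{1-u_j^2})$ can have sum zero at every place. The vectors then make angles $2\pi/3$ with each other, so only $O(P^n)$ triples remain. By (\ref{l4}) and H\"older's inequality each contributes $O(P^{-3n/2})+o(1)$. Letting $P\to\infty$ completes the proof.\qed

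\section{Proof of Theorem \ref{shift}}
We apply Lemma \ref{flat} to both factors and absorb $|1+h/l|^{\pm i\bt}$ into the flat weight. Up to conjugation it suffices to bound
\[
\mathcal S_1=\sum_lw(l/t)p(l)\overline{p'(l+h)},\qquad\mathcal S_2=\sum_lw(l/t)|l|^{2i\bt}p(l)p'(l+h),
\]
where $p,p'$ have ideals $\fa,\fa'$ and lengths $A,A'$ satisfying (\ref{range}).

Suppose first that $AA'\le t^{1-\delta_0}$. In $\mathcal S_1$ we use the second form of (\ref{pdef}) and Poisson summation. If $\nu(r)\nu'(r')\ne0$ and $r\ne r'$, then $N(r-r')\gg(AA')^{-n}$, so $\|r-r'\|\gg t^{\delta_0-1}$. These terms are negligible. The terms $r=r'$ give $\prec Tt^{-\delta}$ by (\ref{diag}).

In $\mathcal S_2$ we fix the divisors $a$ and $a'$ in the first form of (\ref{pdef}). The sum over $l$ is empty unless the greatest common divisor of $a\fa^{-1}$ and $a'\fa'^{-1}$ divides $h\D$. Then $l$ runs over a translate of an ideal $\fq$ with $N(\fq)\ll(AA')^n\prec N(\fq)$. There are $O((AA')^n)$ pairs $a,a'$, so Lemma \ref{vdc} gives $\mathcal S_2\prec Tt^{-\delta}$.

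Now let $AA'>t^{1-\delta_0}$. In (\ref{pdef}) the conjugate of $|l|^{i\bt}|a|^{-2i\bt}$ is $|l|^{i\bt}|b|^{-2i\bt}$. Exchanging the two divisors in $p'$ and separating variables therefore turns $\mathcal S_1$ into $\prec1$ sums of the form $\mathcal S_2$, with $t/A'$ in place of $A'$. It remains to bound $\mathcal S_2$ for
\[
t^{1/2-\delta_0}\ll A,A'\ll t^{1/2+\delta_0}.
\]
Choose $V\in C_c^\infty(\R^n)$ whose translates by $\Oint$ add up to $1$. Poisson summation gives
\[
\mathcal S_2=\sqrt D\sum_{r,r'\in K}V(r')e(-hr')\nu(r)\nu'(r')\int_{\R^n}w(u/t)|u|^{2i\bt}e(u(r-r'))\,du.
\]
The stationary point is $u=-\bt/(\pi(r-r'))$. Up to a negligible error, which also decays rapidly in $r-r'$, the integral is $T^{1/2}|r-r'|^{-2i\bt}w_1(r-r')$ with $w_1$ flat on $(\R^\times)^n$.

We insert (\ref{nudef}) and regard $(a,d)$ and $(a',d')$ as the rows of a matrix $M\in\Lambda$. The three oscillating factors combine to $|\det M|^{-2i\bt}$. With $X=(AA')^n$ we get
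\[
\mathcal S_2=T^{1/2}X^{-1}\Sigma_\Phi(1),
\]
where, in the coordinates (\ref{coord}) and with flat functions $U_1$ and $U_2$,
\[
\Phi(M)=|\det M|^{-2i\bt}U_1(a/A)U_2(a'/A')V(x')e(-hx')w_1(x-x').
\]
Thus $\Phi(M)=|\det M|^{-2i\bt}\Phi_0(\diag(A,A')^{-1}M)$ with $\Phi_0$ flat on $G$. Right multiplication by an upper unipotent element translates $x$ and $x'$ together. Since $h\ne0$ we have $\int V(x)e(-hx)dx=0$. Hence the integrals of $\Phi$ over the cosets of $\SL(2,\R)^n$ vanish.

Apply Sobolev's inequality to $|\det g|^{2i\bt}\Sigma_\Phi(g)$ near $g=1$. Differentiating $\Phi_0$ preserves both its flatness and the vanishing of these integrals, so (\ref{hecke1}) applies to every term. To bound $\|P_\Phi\|^2$ we unfold. The contributing matrices have entries in a fixed fractional ideal, bounded diagonal entries, and off-diagonal entries $O(A/A')$ and $O(A'/A)$. There are $O(T^{2\delta_0})$ of them, so $\|P_\Phi\|\prec T^{\delta_0}$. We conclude that
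\[
\mathcal S_2\prec T^{1/2}\cdot T^{1/2-2\delta_0}\cdot T^{\delta_0}=T^{1-\delta_0}.
\]
This proves the theorem.\qed

\section{Proof of Theorem \ref{box}}
By symmetry we may assume that $N(H)\le N(B)$, so that
\begin{align}\label{half}
N(H)^2\prec T.
\end{align}
In (\ref{boxft}) we may restrict to $|h_j|\le ZH_j$ and $|\xi_j|\le Z/B_j\le ZH_j/t$. By (\ref{pdef}) and Poisson summation,
\[
R_\alpha(h,\xi)=\sqrt D\sum_{r\in K/\Oint}\sum_{r'\in K}\nu(r)\overline{\nu(r')}e(-hr)\mathcal J_h(\xi+r-r'),
\]
where
\[
\mathcal J_h(\xi)=\int_{\R^n}W(u-h)\overline{W(u)}e(u\xi)\,du.
\]
We have $\int|\mathcal J_h|^2\prec T$. So by (\ref{diag}) the terms $r'=r$ contribute
\[
\prec N(B)T\bigl(1+N(H)t^{-\delta}\bigr)\prec T^2\bigl(N(H)^{-1}+t^{-\delta}\bigr)
\]
to (\ref{boxft}), which is acceptable.

The remaining terms have $N(r'-r)\gg A^{-2n}$. Each derivative of $W(u-h)\overline{W(u)}$ in $u_j$ costs a factor $\prec H_j/t$, so we may assume that $r_j'-r_j\prec H_j/t$. We insert a dyadic partition of unity $V((r'-r)/Y)$, with $Y\in(\R^\times)^n$ and $V\in C_c^\infty([1/2,2]^n)$. There are $\prec1$ relevant $Y$, and we fix one.

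From now on we write $H$ for $Z^CH$ with a suitable $C$, which does not affect (\ref{half}) or the claim. Then
\begin{align}\label{sizes}
H_j\ge Z,\qquad|h_j|\le H_j,\qquad t|Y_j|\le H_j,\qquad1\ll X:=A^{2n}N(Y)\ll N(H).
\end{align}
In particular $t^{-C}\le|Y_j|\prec1$. We extend the integral over $\xi$ to $\R^n$ and apply Plancherel's theorem. The contribution of $Y$ to (\ref{boxft}) is then
\[
\mathcal B\prec N(B)\sum_{|h_j|\le H_j}\int_{\|u\|\ll t}\Bigl|\sum_{r\in K/\Oint}\sum_{r'\in K}\nu(r)\overline{\nu(r')}V\Bigl(\frac{r'-r}Y\Bigr)e(-hr-u(r'-r))\Bigr|^2du.
\]
Choose an even $V_0\in C_c^\infty(\R^n)$ whose Fourier transform has modulus at least $1$ on a large fixed cube, and put
\[
\Upsilon(b,y)=\sum_{r,r'\in K}\nu(r)\overline{\nu(r')}V\Bigl(\frac{r'-r}Y\Bigr)V_0(H(r-b))V_0\Bigl(H\Bigl(\frac{r'-r}Y-y\Bigr)\Bigr).
\]
This is a function on $(\R^n/\Oint)\times\R^n$, supported where $y\in[1/4,4]^n$. Its Fourier transform at $(h,uY)$ is the double sum in $\mathcal B$ multiplied by $N(H)^{-2}\widehat V_0(h/H)\widehat V_0(uY/H)$. By (\ref{sizes}) and Plancherel's theorem,
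\begin{align}\label{planch}
\mathcal B\prec N(B)N(H)^4N(Y)^{-1}\iint|\Upsilon(b,y)|^2db\,dy.
\end{align}

We now pass to the group. In the coordinates (\ref{coord}) put $\xi=Hx$ and $\zeta=H((x'-x)/Y-1)$. Let $\mathcal F$ be the class of functions
\[
\Phi(M)=|a'/a|^{2i\bt}\Phi_0(a/A,a'/A,\xi,\zeta)
\]
with $\Phi_0$ flat on $(\R^\times)^{2n}\times\R^{2n}$. They are supported in a tube (\ref{tube}). Right multiplication by
\[
g(b,y)=\begin{pmatrix}1&-b/y\\0&1/y\end{pmatrix}
\]
fixes $a,a'$ and sends $x,x'$ to $(x-b)/y,(x'-b)/y$. Insert (\ref{nudef}) and separate $y$ from the other variables. This writes $\Upsilon(b,y)$ as a sum of $\prec1$ terms $A^{-2n}\Sigma_\Phi(g(b,y))$ with $\Phi\in\mathcal F$, each multiplied by a flat function of $y$.

Work at one place and drop its index. The matrix units $e_{12},e_{22},e_{21}$ and the identity act by
\begin{align*}
e_{12}&=\partial_x+\partial_{x'},&e_{22}&=x\partial_x+x'\partial_{x'},\\
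e_{21}&=xa\partial_a+x'a'\partial_{a'}-x^2\partial_x-x'^2\partial_{x'},&I&=a\partial_a+a'\partial_{a'}.
\end{align*}
The field $\mathsf X=e_{21}+Ye_{22}$ runs along the tube. Indeed
\[
\mathsf X\xi=\xi(Y-x),\qquad\mathsf X\zeta=-(1+\zeta/H)(2\xi+Y\zeta),\qquad\mathsf X\log|a'/a|=Y+Y\zeta/H.
\]
Together with (\ref{sizes}), these formulas show that $\mathcal F$ is preserved by $I_j$, by $\mathsf X_j-2it_jY_j$, and by $H_j^{-1}$ times each matrix unit at the place $j$.

Apply the one-dimensional Sobolev inequality in each of the $2n$ commuting directions $I_j$ and $\mathsf X_j$, using intervals of length $(1+\|Y\|)^{-1}$ and removing the frequency $2t_jY_j$ in the direction $\mathsf X_j$. The map
\[
(b,y,s,s')\mapsto g(b,y)\exp\Bigl(\sum_j(s_j\mathsf X_j+s_j'I_j)\Bigr)
\]
is injective on the resulting region, has Jacobian $\asymp1$, and takes values in a fixed compact set $\mathcal C$. Since $N(B)\prec T/N(H)$ and $A^{2n}=X/N(Y)$, it follows from (\ref{planch}) that
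\begin{align}\label{togroup}
\mathcal B\prec\frac{TN(H)}{vX^2}\max_\Phi\|\Sigma_\Phi\|^2_{L^2(\mathcal C)},\qquad v=N(H)^{-2}N(Y)^{-1},
\end{align}
where the maximum is over $\prec1$ members of $\mathcal F$.

Each of them satisfies the hypotheses of Proposition \ref{hecke} with $\vartheta=0$. The derivative bounds were just proved. The integrals over cosets of $\SL(2,\R)^n$ are negligible, because left multiplication by $\diag(q,1/q)$ fixes $x$ and $x'$ and produces the oscillating factor $|q|^{-4i\bt}$.

Put $\mathcal L=\min(N(H)^{1-4\delta_0},X^{5/4})$. From (\ref{togroup}), (\ref{hecke0}) and Proposition \ref{count} we obtain
\[
\frac{\mathcal B}{T^2}\prec\frac{N(H)}T\Bigl(\mathcal L+\mathcal L\kappa+XL^{-1}+XL^6\kappa\Bigr),
\]
where $L=N(H)^{1/14}$. By (\ref{range}) we have
\[
\kappa=N(H)^{-3/2}A^{2n}X^{-1}\ll TN(H)^{-3/2}X^{-1}.
\]
Using also (\ref{half}) and $X\ll N(H)$, we conclude that
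\[
\frac{\mathcal B}{T^2}\prec N(H)^{-4\delta_0}+N(H)^{-1/4}+N(H)^{-1/14}.
\]
This proves the theorem.\qed

\end{document}
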